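\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\veps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
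\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Lagrangian Mean Curvature Flow Through Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a complete exact Stein Calabi--Yau manifold with stably trivial tangent bundle, the mean curvature flow of any closed, embedded, exact, zero-Maslov Lagrangian continues for all time as an integral Brakke flow which remains Lagrangian. There is no hypothesis on the dimension, the symmetry or the singularities. The almost-calibrated condition is preserved, and if the ambient manifold is convex at infinity then the flow subconverges to a finite sum of special Lagrangian cycles. The flow is obtained from special Lagrangian translators, which we construct using Bridgeland stability conditions on a lattice model of the category of microlocal sheaves.
\end{abstract}

\maketitle

\section{Introduction}

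R.\ Thomas and S-T.\ Yau \cite{TY} proposed that special Lagrangians should be found by mean curvature flow. In the form given to this programme by D.\ Joyce \cite{Joyce}, the flow of a Lagrangian with unobstructed Floer cohomology should continue through its singularities for all time, and converge to a finite union of special Lagrangian integral currents. Singularities cannot be avoided, as was shown by A.\ Neves \cite{Neves}, and by G.\ Sz\'ekelyhidi \cite{Sz} for compact almost-calibrated surfaces.

Work on continuing the flow has so far proceeded one singularity model at a time. A.\ Wood \cite{Wood} proved that the singularities of almost-calibrated $O(n)$-equivariant flows are Lawlor neck pinches. Neck pinches have since been studied without symmetry by Y.\ Li and Sz\'ekelyhidi \cite{LiSz}, and constructed with precise rates by M.\ Stolarski and W-B.\ Su \cite{SS}. The flow of surfaces was continued past neck pinches by J.\ Lotay, F.\ Schulze and Sz\'ekelyhidi \cite{LSS}, and Lotay and G.\ Oliveira \cite{LO} constructed flows through neck pinches with circle symmetry. In general, however, no classification of singularities is in sight. On the other hand, the weak flows of T.\ Ilmanen \cite{Ilmanen} always exist, but nothing in their construction keeps them Lagrangian after the first singular time.

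In this work we construct a weak flow which does remain Lagrangian. Throughout, $(X,\omega,\Omega)$ is a complete Ricci-flat K\"ahler $n$-fold with a normalised parallel holomorphic volume form. We assume that
\begin{equation}\label{eq-X}
\text{$X$ is Stein,\quad $\omega=dd^c\varphi$,\quad and $TX$ is stably trivial as a complex vector bundle.}
\end{equation}
The last condition is automatic if $n\le3$, or if $X$ is an affine complete intersection. Examples therefore include the Stenzel metric on $T^*S^n$, and any complete exact Calabi--Yau metric on a Milnor fibre. A Lagrangian $L$ is \textbf{exact} if $d^c\varphi|_L$ is exact, and \textbf{zero-Maslov} if $\Omega|_L=e^{i\theta}\vol_L$ for a continuous function $\theta:L\to\R$. Our main result is long-time existence.

\begin{theorem}\label{thm-flow}
Let $X$ satisfy \eqref{eq-X}, and let $L\subset X$ be a closed, connected, embedded, exact, zero-Maslov Lagrangian. Then there exist an integral Brakke flow $(\mu_t)_{t\ge0}$ and cycles $Y_t$, which are the time slices of a locally integral current in $X\times[0,\infty)$ with boundary $L\times\{0\}$, such that:
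\begin{enumerate}
\item[(i)] $\mu_0=\mathcal H^n\res L$, $Y_0=L$ and $\|Y_t\|\le\mu_t$.
\item[(ii)] For almost every $t$, the tangent planes of $\mu_t$ are Lagrangian $\mu_t$-almost everywhere.
\item[(iii)] Both $\mu_t$ and $Y_t$ agree with the smooth flow of $L$ until its first singular time.
\item[(iv)] If $\theta(L)\subset[a,b]$ with $b-a<\pi$, then for almost every $t$ we have $\mu_t=\|Y_t\|$, and the Lagrangian angle of $Y_t$ lies in $[a,b]$.
\end{enumerate}
\end{theorem}

We say that $X$ is \textbf{convex at infinity} if it has a proper function, bounded below and with bounded gradient and Hessian, whose Hessian has non-negative trace on every $n$-plane outside a compact set. Asymptotically conical manifolds have this property.

\begin{theorem}\label{thm-conv}
If in addition $X$ is convex at infinity, then there are times $t_j\to\infty$ such that $Y_{t_j}$ converges to a finite sum $\Sigma_1+\dots+\Sigma_r$ of compactly supported special Lagrangian integral cycles. This sum is homologous to $L$, and $\sum_i\vol(\Sigma_i)\le\vol(L)$.
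\end{theorem}

These theorems give the existence and convergence parts of Joyce's conjecture for such $X$ and $L$, in a measure-theoretic form. We do not prove uniqueness or partial regularity of the flow, we do not identify the $\Sigma_i$ in the Fukaya category, and we do not treat compact $X$.

The flow is a limit of translators in $X\times\C$, as in Ilmanen's elliptic regularisation. A Lagrangian translator is a special Lagrangian for an exponentially weighted volume form (see \cite{Su}), so we need an existence theorem for special Lagrangians with boundary. Minimising area among Lagrangians does not provide one, by the work of R.\ Schoen and J.\ Wolfson \cite{SW,Wolfson}; a variational approach which incorporates Floer theory was proposed by Li \cite{Li}. We prove the following. Here a Legendrian is \textbf{quantisable} if it is the microsupport of a compactly supported sheaf with one-dimensional microstalks, and we identify it with its Lagrangian projection.

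\begin{theorem}\label{thm-obstacle}
Equip $\C^N$ with a K\"ahler form $\sum_a\rho_a(z_a)\,dx_a\wedge dy_a$ and a nowhere vanishing holomorphic $N$-form $\Omega$. Let $\Lambda$ be a closed, connected, embedded, quantisable Legendrian, and write $\Omega|_\Lambda=e^{i\psi}|\Omega|$ with $\psi:\Lambda\to\R$ continuous. Then there is a locally integral Lagrangian cycle $Y$ with $\int|\Omega|\,d\|Y\|\le2\int_\Lambda|\Omega|$ such that, as complex measures,
\begin{equation}\label{eq-obstacle}
Y\res\Omega=k\,\Omega|_\Lambda+\nu,\qquad \nu\ge0,\qquad \mathbf 1_{\{\psi>\pi\}}\le k\le\mathbf 1_{\{\psi\ge0\}},
\end{equation}
for some measurable function $k$ on $\Lambda$.
\end{theorem}

Thus $Y$ consists of a part of $\Lambda$ of high angle, closed up by a special Lagrangian current of angle zero. We say that $Y$ \textbf{solves the obstacle problem} for $\Lambda$.

To find $Y$, we replace sheaves by a lattice model and construct on it a Bridgeland stability condition whose central charge is the period of $\Omega$, with estimates independent of the mesh. The cycle $Y$ is a limit of Harder--Narasimhan truncations. In one variable the stability condition is modelled on that of Thomas \cite{Thomas}. The passage to several variables uses a form of the quadratic inequality in Y.\ Liu's construction on products \cite{Liu}, propagated as in Bayer--Macr\`i--Stellari \cite{BMS}. The use of piecewise linear, non-Archimedean models for the special Lagrangian problem is advocated by Haiden--Katzarkov--Kontsevich--Pandit \cite{HKKP}.

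Section \ref{sec-prelim} collects background on sheaves and stability conditions. Theorem \ref{thm-obstacle} is proven in Section \ref{sec-static}, and Theorems \ref{thm-flow} and \ref{thm-conv} in Section \ref{sec-flow}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Sheaves and Legendrians}

We refer to \cite{KS,GKS,Guillermou,Tamarkin} for the material in this section. Let $\kk=\mathbb F_2$, and use coordinates $(x,\xi,\beta)$ on $J^1\R^N$. We work in the derived $\infty$-category of sheaves $F$ of $\kk$-vector spaces on $\R^N_x\times\R_\beta$ with $F*\kk_{[0,\infty)}\cong F$. The microsupport of $F$ determines a subset of $J^1\R^N$, whose projection to $T^*\R^N$ we call the \textbf{shadow} of $F$. For a continuous function $g$, let $\kk_g$ be the constant sheaf on $\{\beta\ge g(x)\}$. Its shadow is the graph of $dg$, and
\begin{equation}\label{eq-hom}
\Hom^*(\kk_g,\kk_{g'})=H^*(\R^N,\{g'<g\}).
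\end{equation}

Write $F\langle s\rangle$ for the translate of $F$ in $\beta$. For $s\ge0$ there is a natural map $F\to F\langle s\rangle$, whose cone we denote by $F/s$. We say $F$ is \textbf{killed by} $s$ if this map is zero. More generally, a Hamiltonian $H\ge0$ which is constant outside a compact set gives an autoequivalence $\phi^H$ and a natural map $F\to\phi^HF$, with cone $C_HF$. The sheaf $C_HF$ has shadow in $\operatorname{supp}H$, is killed by $2\sup H$, and vanishes if the shadow of $F$ misses $\operatorname{supp}H$. Hence $C_{H+H'}=C_H\oplus C_{H'}$ when the supports are disjoint. The Heisenberg group also acts. On sheaves with shadow in a fixed bounded set, an element of size $\delta$ is naturally $C\delta$-interleaved with the identity.

We call $F$ \textbf{tame} if it is bounded above and agrees, in each bounded range of degrees, with a Hamiltonian image of an $\R$-constructible sheaf, or is a finite extension of such sheaves. It then has a microstalk at almost every point of its microsupport. Let $|F|_j$ be the volume measure of the shadow, weighted by the dimension of the microstalks in degree $-j$, and let
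\[|F|^q:=\sum_je^{q\pi j}|F|_j.\]
Degrees of microstalks depend on a convention only up to a bounded amount, which will not matter. If $F$ is bounded, the Euler characteristics of the microstalks define an integral Lagrangian cycle $\CC(F)$ in $T^*\R^N$ with $\|\CC(F)\|\le|F|^0$.

Let $S,F$ be tame, with $S$ bounded and one of them compactly supported, and suppose that their shadows meet transversely at generic points. The family $s\mapsto\Hom^{-j}(S\langle s\rangle,F)$ is a sum of interval modules, or \textbf{bars}. Let $n_j(S,F)$ be their number and $\lambda_j(S,F)$ their total length. Microlocal Morse theory \cite[\S\S5.4, 7.5, 9.5]{KS} gives the following.

\begin{theorem}\label{thm-morse}
The endpoints of the bars correspond to a basis of the homomorphisms between the microstalks at the intersection points, with degrees matching up to a bounded error. Under $\phi^{sH}$ the endpoints move with speed $H$. If $S=\kk_u$ and $F$ is microlocally $\kk_g[j]$ at an intersection point, then that point contributes to $\Hom^*(S,C_{sH}F)$ in degree $\operatorname{ind}\nabla^2(g-u)-j$.
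\end{theorem}

Suppose that the graphs of $du_c$, $c\in\R^N$, form a smooth foliation, and that $H$ has compact support. By the coarea formula,
\begin{align}
\int\sum_je^{q\pi j}\lambda_j(\kk_{u_c},C_HF)\,dc&\le C\int_0^1\!\!\int H\,d|\phi^{sH}F|^q\,ds,\label{eq-crofton}\\
\int w(c)\sum_j(-1)^j\lambda_j(\kk_{u_c},C_HF)\,dc&=\int_0^1\CC(\phi^{sH}F)\big(Hw(c)\,dc\big)\,ds,\label{eq-index}
\end{align}
where $F$ is bounded in the second line. We will often use that two $\delta$-interleaved families of bars have total lengths differing by at most $2\delta$ times the number of bars.

Quantisable Legendrians are supplied by the next theorem. It combines the existence of rank one microlocal sheaves over $\mathbb F_2$ \cite{Guillermou}, relative doubling \cite[\S7]{NS}, and invariance under isotopy \cite{GKS}.

\begin{theorem}\label{thm-double}
Let $\Theta\subset J^1\R^N$ be a compact embedded Legendrian with smooth boundary and vanishing Maslov class. Join $\Theta$ to a small Reeb push-off of itself by a cusp edge along $\partial\Theta$. The resulting closed Legendrian is quantisable, as is any Legendrian isotopic to it through embeddings.
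\end{theorem}

\subsection{Toric Varieties}\label{sub-toric}

We use a version of the coherent--constructible correspondence \cite{FLTZ}. A finite decomposition of a convex set $D\subset\R^N$ into integral polyhedra determines a toric variety $\cX\to\operatorname{Spec}\kk[T]$, whose fan is the cone over the decomposition. All sheaves on $\cX$ will be torus-equivariant. Characters are integral affine functions, and line bundles $\cO(g)$ correspond to functions $g$ which are integral affine on each cell. A cell $\Delta$ determines an affine chart and an orbit closure $V_\Delta\subset\{T=0\}$.

On the chart of $\Delta$ there is a colimit-preserving functor taking $\cO(g)$ to $\kk_g|_{\Delta\times\R}$. These functors glue over the closed cells to a functor $\kappa$, under which $T$ becomes the map $F\to F\langle1\rangle$. We denote its right adjoint by $\Pi$. By \eqref{eq-hom} and Demazure's formula for the cohomology of toric line bundles, $\kappa$ is fully faithful on line bundles. Hence $\Pi\kappa E\cong E$ for bounded coherent complexes $E$.

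\begin{lemma}\label{lem-microstalk}
Suppose the decomposition is a unimodular triangulation or a product of decompositions of $\R$. Consider a generic point of the microsupport of $\kappa E$ over an interior cell $\Delta$, given by the $1$-jet of an affine function $\ell$. Up to shift, the microstalk there is the invariant part of
\[R\Gamma\big(E\otimes^L\cO_{V_\Delta}(-\lceil\ell\rceil)\big).\]
Here $\ell$ is integral on $\Delta$, and $\lceil\ell\rceil$ is obtained by rounding up on the star of $\Delta$, in each variable separately in the product case.
\end{lemma}

\begin{proof}
For $E=\cO(g)$, both sides vanish unless $g=\ell$ on $\Delta$. In that case they are the cohomology of the star relative to $\{g<\ell\}$ and to $\{g<\lceil\ell\rceil\}$ respectively. For a triangulation these two sets retract onto the same subcomplex of the link, and the product case follows by the K\"unneth formula. The isomorphism is induced by an inclusion, so it is natural in $g$ and extends to complexes of line bundles.
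\end{proof}

\subsection{Stability Conditions}

We measure the phases of a stability condition \cite{Bridgeland} in radians, so that $[1]$ adds $\pi$. If $E$ has Harder--Narasimhan factors $E_k$ of phases $\phi_k$, define
\begin{gather*}
\mm_E:=\sum_k|Z(E_k)|\,\delta_{\phi_k},\qquad \mm^q(E):=\int e^{q\phi}\,d\mm_E,\qquad \mm:=\mm^0,\\
\len_\alpha(E):=\int_\alpha^{\alpha+\pi}\sin(\phi-\alpha)\,d\mm_E.
\end{gather*}
The number $\len_\alpha(E)$ is a non-negative additive function of the zeroth cohomology of $E$ in the heart of phases $(\alpha,\alpha+\pi]$. It is therefore subadditive on exact triangles. So is $\mm^q$, being a multiple of $\int e^{q\alpha}\len_\alpha d\alpha$; this is Ikeda's inequality \cite{Ikeda}. In particular $2\mm=\int\len_\alpha d\alpha$.

Our categories will have a finite length heart, and hence a total dimension function. We consider only stability conditions for which $Z$ is bounded on simple objects and $|Z|\ge c\dim$ on semistable objects. By Bridgeland's deformation theorem \cite[Theorem 7.1]{Bridgeland}, these are locally parametrised by their central charges. Moreover a path $Z_s$ lifts uniquely for as long as $|\partial_sZ_s|\le C|Z_s|$ on semistable objects, and phases and logarithms of masses are then $C$-Lipschitz.

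\begin{lemma}\label{lem-variation}
Along a smooth path, for almost every $s$,
\[\partial_s\mm^q(E)=\sum_M\mm^q(M)\,\re\Big((1-iq)\frac{\partial_sZ(M)}{Z(M)}\Big),\]
where $M$ runs over the stable factors of $E$. In a holomorphic family, $\log\mm^q(E)$ is subharmonic.
\end{lemma}

\begin{proof}
If $M$ is semistable at $s$, then at $s+\delta$ its phases lie in an interval of length $O(\delta)$, so $\mm^q(M)=|Z(M)^{1-iq}|(1+O(\delta^2))$. Since $\mm^q(E)\le\sum_M\mm^q(M)$ with equality at $s$, the formula holds wherever $\mm^q(E)$ is differentiable.

Near a given point, the Harder--Narasimhan filtration refines the one at that point. As $z\mapsto|z^{1-iq}|$ is locally convex, $\mm^q(E)\ge\sum_k|Z(E_k)^{1-iq}|$ with equality at the point. The logarithm of the right-hand side is subharmonic, which gives the sub-mean value inequality.
\end{proof}

\section{Special Lagrangian Currents in $\C^N$}\label{sec-static}

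In this section we prove Theorem \ref{thm-obstacle}. Write
\[\Omega_0:=\bigwedge_a(dy_a-i\,dx_a),\qquad\Omega=e^f\Omega_0,\]
and use the Darboux coordinates $x_a$ and $\xi_a=\int_0^{y_a}\rho_a\,dy$.

By the Federer--Fleming compactness theorem, the conclusion of Theorem \ref{thm-obstacle} is preserved under locally smooth convergence of the data. We may therefore assume that each $\rho_a$ equals $1$ outside a compact set, that $f$ has an imaginary period in each variable, and that $\Lambda$ is generic. It is also enough to construct $Y$ over $\{|x|_\infty<R_0-3\}$ for an arbitrarily large $R_0$.

Let $m$ be a large power of $2$, and let $h=R_0/m$ be the mesh. The notation $\lesssim$ hides constants which are independent of $m$ and of the objects considered.

\subsection{The Lattice Category}

We begin with one variable. The points of $h\Z\cap[-R_0,R_0]$ divide $\R$ into intervals and two half-lines, which we call \textbf{columns}. A \textbf{staircase} is a function which is affine on each column, with slopes in $h\Z$ and values in $h^2\Z$ at the vertices.

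In each column we place a \textbf{marked point} at every height $\xi\in h(\Z+\frac12)$. Its $x$-coordinate is the midpoint of the column, or $\pm(R_0+\frac h2)$ for the half-lines. We regard the marked points as points of $\C$. We perturb their $y$-coordinates by $o(h)$, by amounts which are eventually constant at the top and bottom of each column, so that no three points from different columns are collinear.

Up to a constant, a staircase is determined by the set of marked points below the graph of its derivative. Adding a point $p$ to this set adds a function $s_p$, which has slope $h$ on the column of $p$ and slope $0$ elsewhere. If $p$ is to the left of $p'$, normalise $s_p(+\infty)=h^2$ and $s_{p'}(-\infty)=0$. The minimum and maximum of $h^2$ and $s_p+s_{p'}$ are then $s_p$ and $s_{p'}+h^2$, so there is an exact sequence
\begin{equation}\label{eq-flip}
0\to\cO(g+s_p)\to\cO(g+h^2)\oplus\cO(g+s_p+s_{p'})\to\cO(g+s_{p'}+h^2)\to0.
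\end{equation}

In $N$ variables we use the product decomposition, and a staircase is a sum $\sum_ag_a(x_a)$. The toric variety $\cX$ of Section \ref{sub-toric} is the fibre product over $\kk[T]$ of $N$ smooth surfaces, and $T$ corresponds to $\langle h^2\rangle$. The \textbf{lattice category} $\cC$ consists of the bounded coherent complexes on $\cX$ which are killed by a power of $T$. We write $E(g):=\RHom(\cO(g),E)$. Fixing $g_a$ for some indices $a$ gives an object of the lattice category in the other variables, which we call a \textbf{slice} of $E$.

Let $\ell_\tau=y-\tau x$. A real number $\tau$ is a \textbf{wall} if $\ell_\tau$ takes the same value at two marked points. The walls form a discrete set. Suppose no component of $\tau\in\R^N$ is a wall. For $c\in\R^N$ let $g_{\tau,c}$ be the staircase which has the points $\{\ell_{\tau_a}<c_a\}$ below it, and let $P_\tau$ be the partially ordered set of all the functions in $g_{\tau,c}+h^2\Z$, $c\in\R^N$.

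\begin{lemma}\label{lem-heart}
The functor $E\mapsto(E(g))_{g\in P_\tau}$ identifies $\cC$ with the complexes of representations of $P_\tau$ of finite total cohomological dimension.
\end{lemma}

\begin{proof}
The difference of two elements of $P_\tau$ is monotone in each variable, so the set where it is negative is empty or contractible. By \eqref{eq-hom}, the corresponding line bundles have the morphisms of the poset and no higher extensions. Any staircase is obtained from $P_\tau$ by finitely many transpositions of adjacent marked points, so by \eqref{eq-flip} these line bundles generate all the others. They therefore form a tilting family.

The transpositions needed involve only points within a bounded distance of the range of slopes of the staircase. Hence $E$ has finite total dimension on $P_\tau$ exactly when its twist by each line bundle has finite-dimensional cohomology, summed over all characters. As $\cX$ is projective over $\kk[T]$, this says that $E\in\cC$.
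\end{proof}

We denote the resulting finite length heart by $\cA_\tau$. Degrees in $\cA_\tau$ and degrees of coherent cohomology differ by at most $N$. Define the \textbf{Crofton norms}
\[\Cr^q_\tau(E):=h^2\int_{\R^N}\sum_{g\in g_{\tau,c}+h^2\Z}\ \sum_je^{q\pi j}\dim H^{-j}E(g)\,dc,\qquad \Cr^q:=\int_{[0,1]^N}\Cr^q_\tau\,d\tau,\]
and omit $q$ when it is zero.

By \eqref{eq-flip}, there is a finitely supported function $n_E$ on $N$-tuples of marked points, with zero sum in each variable, such that $\sum_{b\in h^2\Z}\chi(E(g+b))$ is the sum of $n_E$ over the tuples above $g$. For a form $\Upsilon=d_1\cdots d_NF$, where $d_a$ is the differential in $z_a$, we set $Z_\Upsilon(E):=h^2\sum n_E(p)F(p)$. In particular,
\begin{equation}\label{eq-charge}
Z_{w(\ell_\tau)d\ell_\tau}(E)=h^2\int w(c)\sum_{g\in g_{\tau,c}+h^2\Z}\chi(E(g))\,dc.
\end{equation}
A simple object of $\cA_\tau$ corresponds to a product of segments between consecutive marked points, and its charge is $h^2$ times the integral of $\Upsilon$ over this product.

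In one variable, a \textbf{brick} is a shift of $\cO_{V_\Delta}$ twisted by a character. Each brick has $\Cr\lesssim h^3$.

\begin{lemma}\label{lem-bricks}
If $N=1$ and $E\in\cC$ is killed by $T$, then $E$ is an iterated extension of $\lesssim h^{-3}\Cr(E)$ bricks.
\end{lemma}

\begin{proof}
Since $R\Gamma$ has amplitude $[0,1]$, the norm of $E$ is the sum of the norms of its cohomology sheaves. So we may assume that $E$ is a sheaf on the chain of rational curves $\{T=0\}$. Let $l$ be the length of its torsion, and let $r$ be the sum of its ranks on the components. The restrictions to the components, modulo torsion, split into $r$ line bundles, of degrees $d_i$ say. Their sum differs from $E$ by a kernel and cokernel of length $\lesssim l+r$. Thus $E$ is an extension of $\lesssim l+r+\sum|d_i|$ bricks.

For $\tau\in[0,1]$, the staircase $g_{\tau,c}$ has any prescribed slope on a prescribed column for an interval of $c$ of length comparable to $h$. Also $\cO(g_{\tau,c})$ has bounded degree on each component. Each composition factor of the torsion therefore contributes $\gtrsim h^3$ to $\Cr(E)$ through $H^0$. A line bundle of degree $d_i$ contributes $\gtrsim h^3(|d_i|-C)$, through sections vanishing at the nodes if $d_i>0$, and through $H^1$ if $d_i<0$. Finally $\Cr_\tau(E)\ge|Z_{d\ell_\tau}(E)|$, and $Z_{d\ell_\tau}(E)$ is affine in $\tau$ with slope $\pm h^3r$. So $h^3r\lesssim\Cr(E)$.
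\end{proof}

For $N\ge2$ the variety $\cX$ is singular, and $\kappa E$ need not be bounded. The following lemma controls it in each degree.

\begin{lemma}\label{lem-mass}
There are $q_0<0$ and $C$ depending only on $N$ with the following property. Suppose $E\in\cC$ has cohomology in a fixed bounded range of degrees. Then
\[|\kappa E|^{q_0}\big(\{|x|_\infty\le R_0-1\}\big)\lesssim h^{-2}\Cr(E/T),\]
and the cohomology sheaves of $\kappa E$ below a fixed degree are killed by $Ch^2$.
\end{lemma}

\begin{proof}
The shadow of $\kappa E$ is a union of faces of volume $h^N$. Fix one, over a cell with $V_\Delta=\prod V_a$. Let $b_j$ be the total dimension in degree $-j$ of the microstalks above it, which are given by Lemma \ref{lem-microstalk}. Let $b$ be the total dimension obtained when $\cO_{V_\Delta}$ is replaced by the perfect complex $Q=\bigotimes_a\mathrm{pr}_a^*\cO_{V_a}$.

The cohomology of $Q$ is $\cO_{V_\Delta}$ in degree zero, and a sum of translates of $\cO_{V_\Delta}$ in each of the degrees $-1,\dots,1-N$. Hence $b_j\le b+C\sum_{i\le j-2}b_i$, and so $b_j\lesssim C^jb$.

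As $Q$ is killed by $T$, the number $b$ does not decrease if $E$ is replaced by $E/T$. It is computed by applying one functor in each variable, and a brick contributes a bounded amount to boundedly many faces. Applying Lemma \ref{lem-bricks} to the slices in each variable in turn, the sum of $b$ over all faces is $\lesssim h^{-N-2}\Cr(E/T)$. This proves the first claim.

The stalks of $\kappa E$ are Tor groups over the rings of the charts. There are finitely many such rings, and each is smooth where $T\ne0$. So a fixed power of $T$ annihilates all their Tor groups beyond a fixed degree (see \cite{IT}).
\end{proof}

\subsection{Cutting into Boxes}

A \textbf{box} is a product of rectangles in the $(x_a,\xi_a)$-planes. A rectangle which meets an end column is extended horizontally to infinity, and this extension is ignored when measuring size. We say that $E$ is \textbf{supported} in a box if $E(g)=0$ whenever the graph of some $dg_a$, including its vertical jumps, misses the corresponding rectangle. By Theorem \ref{thm-morse}, this holds for $\Pi F$ if $F$ is killed by some $s$ and has shadow in the box.

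\begin{lemma}\label{lem-cut}
Let $d\ge1$ and $R\ge C\sqrt d$ be integers, and let $K$ be the $2N$-th derived tensor power of $\kk[T]/T^d$ over $\kk[T]$. There is a random collection of exact $\kk[T]$-linear functors $\Phi_1,\Phi_2,\dots$ and $\Phi_*$ on $\cC$, with exact triangles
\[\bigoplus_i\Phi_iE\to E\otimes K\to\Phi_*E,\]
which have the following properties.
\begin{enumerate}
\item[(a)] If $E$ is killed by $T$, then $\EE\Cr(\Phi_*E)\lesssim\sqrt d\,R^{-1}\Cr(E)$.
\item[(b)] The values of $\Phi_i$ are supported in a box of size $\lesssim Rh$, except when $d>1$ and the box meets an end column.
\item[(c)] If $E$ is supported in a box of size $\delta\ge h\sqrt d$, then with probability $1-O(\delta/Rh)$, the object $\Phi_*E$ and all but one of the $\Phi_iE$ vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N=1$. Choose an $R$-periodic function $\eta:\Z\to\{0,\dots,d\}$ with bounded second differences. We require that in each period it equals $d$ outside an interval of length $O(\sqrt d)$, which we call a gap, and that it vanishes at several consecutive points of the gap. Extend $\eta$ linearly.

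The Hamiltonian $h^2\eta(x/h)$ acts on sheaves by a shear in $\beta$. The Hamiltonian $h^2\eta(\xi/h)$ acts by the conjugate of this under the Fourier transform \cite{Tamarkin}. We translate the two by independent random offsets. In the first we omit any gap meeting an end column. For either Hamiltonian $H$ there is a triangle
\[C_HF\to F/dh^2\to C_{dh^2-H}\phi^HF,\]
whose first term is a direct sum over the strips between the gaps.

Apply this in $x$, and then in $\xi$ to each strip. If $d>1$, we leave the two end strips uncut in $\xi$ by using the constant Hamiltonian $dh^2$ there. Composing with $\kappa$ and $\Pi$ defines the functors, and (b) holds.

By Lemma \ref{lem-microstalk}, a microstalk of $\kappa E$ is computed by staircases which may be chosen freely away from one cell. So if $E$ is supported in a box, the shadow of $\kappa E$ lies within $O(h)$ of that box. The Hamiltonians move points by $O(h\sqrt d)$, and (c) follows.

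For (a), it is enough by Lemma \ref{lem-bricks} to treat a brick. With probability $1-O(\sqrt d/R)$ it is annihilated by $\Phi_*$. In any case, near the brick each Hamiltonian is an integral affine function plus one of finitely many fixed functions. So before $\Pi$ is applied, we have a bounded extension of lattice translates of finitely many fixed sheaves. The bricks in the end columns are moved by at most $h$. Hence the result has $\Cr\lesssim h^3$.

These functors are given by bimodules over $\kk[T]$, so for general $N$ they act in any one variable, compatibly with slices in the others. We apply them in each variable in turn. The Crofton norm is an integral of the norms of slices, so the three properties persist.
\end{proof}

If $E$ is killed by $T^d$, then $E\otimes K$ is a direct sum of $4^N$ shifts of translates of $E$.

\subsection{The Flat Stability Condition}

All stability conditions on $\cC$ will be invariant under $\langle h^2\rangle$. A stable object is not isomorphic to its translate, and so \emph{stable objects are killed by $T$}.

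Let $\mathbb D_a$ be the union of the upper half-plane $\HH$ and the real numbers which are not walls in the $a$-th variable. Let $Z_\tau$ be the charge of $\bigwedge(dy_a-\tau_adx_a)$. For real $\tau$ it is positive on $\cA_\tau$, and we let $\sigma(\tau)$ be the stability condition in which all of $\cA_\tau$ has phase $0$. Its mass $\mm^q$ is $\Cr^q_\tau$.

\begin{proposition}\label{prop-family}
The stability conditions $\sigma(\tau)$ extend to a continuous family over $\prod\mathbb D_a$, with central charges $Z_\tau$. If $M$ is $\sigma(\tau)$-semistable, then $Z(M)$, as an affine function of any one variable $\tau_a$, has no zero in $\HH$.
\end{proposition}

\begin{proof}
We use induction on $N$. Write $\tau=(\tau',\tau_N)$, and fix an interval $I$ between consecutive walls in the last variable.

\emph{Real $\tau_N$.} By Lemma \ref{lem-heart}, objects of $\cC$ are modules, in the lattice category of the first $N-1$ variables, over the $\kk[T]$-algebra of the poset $P_{\tau_N}$. This algebra is free over $\kk[T]$, so the associated monad is a sum of translations and is exact for each t-structure of $\sigma(\tau')$. These t-structures therefore lift to $\cC$. We obtain a stability condition in which $M$ is semistable of phase $\phi$ exactly when all its slices $M_l$ are. For such $M$,
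\[Z_\tau(M)=\sum_l(\Delta y_l-\tau_N\Delta x_l)Z_{\tau'}(M_l)\]
is $e^{i\phi}$ times a real affine function of $\tau_N$, where $(\Delta x_l,\Delta y_l)$ are the segments between consecutive marked points. It therefore has no zero in $\HH$.

\emph{Deformation into $\HH$.} Move $\tau_N$ from $I$ along a compact path on which the deformation exists. Call an object bad if its charge has a zero in $\HH$. For $\tau_N\in\HH$, an object is good exactly when $\partial_{\tau_N}Z/Z$ lies in the closed disc
\begin{equation}\label{eq-disc}
\{(\tau_N-\zeta)^{-1}:\im\zeta\le0\}\cup\{0\}.
\end{equation}
For a semistable object, this ratio is a convex combination of the ratios of its stable factors. So a bad semistable object has a bad stable factor.

Stability is an open condition, as objects of bounded dimension have only finitely many charges. Follow the bad factor back along the path until it ceases to be stable, and repeat. Each repetition lowers the mass by a definite amount, while the logarithm of the mass is uniformly Lipschitz along the path. After finitely many steps we reach a bad semistable object over $I$, which is impossible.

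Therefore $|\partial_{\tau_N}Z|\le|Z|/\im\tau_N$ on semistable objects. It follows that the deformation extends to a family $\sigma^I$ over $\HH\cup I$, which is continuous in all the variables by uniqueness of lifts.

\emph{Independence of $I$.} Let $I$ and $I'$ be the intervals to the left and right of a wall $\tau_0$. It is enough to show that $\sigma^I=\sigma^{I'}$ when $\tau'$ is real and $\tau_N=\tau_0+i\delta$ with $\delta$ small. Let $\cA$ and $\cA'$ be the two hearts.

Crossing the wall transposes disjoint pairs of consecutive points $p,p'$, with $p$ to the left of $p'$. It replaces each corresponding staircase $g+s_p$ by $g+s_{p'}$. Let $\mathcal S\subset\cA$ consist of the representations supported on the replaced staircases. By \eqref{eq-flip}, $\mathcal S[1]\subset\cA'$, and the kernel of the largest quotient in $\mathcal S$ of an object of $\cA$ lies in $\cA\cap\cA'$.

For $\sigma^I$, the simple objects of $\cA$ have phase $-\frac\pi2$ if they lie in $\mathcal S$, and phase $O(\delta)$ otherwise. So $\cA$ is its heart of phases $[-\frac\pi2,\frac\pi2)$. For $\sigma^{I'}$, the simple objects of $\cA'$ have phase $\frac\pi2$ if they lie in $\mathcal S[1]$, and phase $O(\delta)$ otherwise. Since $\Hom(\mathcal S[1],\cA)=0$, every object of $\cA$ has $\sigma^{I'}$-phases in $[-\frac\pi2,\frac\pi2)$. The two stability conditions have the same heart and central charge, so they coincide.

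Finally, we could have treated any variable last. The resulting families agree at real points, and hence everywhere. This gives the second statement for every $a$.
\end{proof}

Let $\sigma_0:=\sigma(i,\dots,i)$, whose central charge is $Z_{\Omega_0}$, and denote its masses by $\mm^q_0$. Let $dP=\prod_a d\tau_a/\pi(1+\tau_a^2)$ and $\langle\tau\rangle=\prod_a(1+|\tau_a|)$.

\begin{proposition}\label{prop-flat}
Each $\cA_\tau$ has $\sigma_0$-phases in $(-N\pi,N\pi)$. Moreover
\begin{equation}\label{eq-flat}
\Cr^q_\tau\lesssim\langle\tau\rangle\,\mm_0^q,\qquad \log\mm^q_0\le\int\log\Cr^q_\tau\,dP,\qquad\mm^q_0\lesssim\Cr^q.
\end{equation}
\end{proposition}

\begin{proof}
The charge of a simple object of $\cA_\tau$ has its zero in each variable on $\R\cup\{\infty\}$. Move the variables into $\HH$ one at a time. Whenever the object is semistable, its stable factors have the same zero in the moving variable as it does. Over the real axis this is because they lie in a single slice, and over $\HH$ it is because the ratio $\partial Z/Z$ is an extreme point of \eqref{eq-disc}. The factors thus remain stable and of equal phase nearby. Semistability of this object is therefore open as well as closed, so it holds everywhere, with phase $\sum_a\arg(\Delta y_a-\tau_a\Delta x_a)$. This gives the first claim. It also shows that the mass $\mm^q$ of a fixed object is $O(\langle\tau\rangle)$ on $\prod\mathbb D_a$.

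By Proposition \ref{prop-family} and Lemma \ref{lem-variation}, $\mm(E)$ is non-decreasing in $\im\tau_a$, and $|\nabla_{\tau_a}\log\mm(E)|\le1/\im\tau_a$. Join a real point $\tau_a$ to $i$ by going up to height $1+|\tau_a|$, across, and down. This gives the first inequality for $q=0$, and the general case follows from the bound on phases.

The second inequality is the Poisson inequality for the subharmonic function $\log\mm^q(E)$, applied in each variable. It is justified by the growth bound above. For the third, use the first inequality in the second for $\tau\notin[0,1]^N$, absorb the resulting multiple of $\log\mm_0^q$, and apply Jensen's inequality.
\end{proof}

\subsection{Variable Volume Forms}

We now deform $\Omega_0$ to $\Omega$. We first express periods in terms of \eqref{eq-charge}.

\begin{lemma}\label{lem-radon}
Let $u$ be entire, with an imaginary period in each variable. On $\{|x|_\infty\le R_0+1\}$ we have
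\[u\,\Omega_0=\int w_\tau(\ell_\tau)\,d\ell_\tau\,d\tau,\qquad\text{with}\quad\int\langle\tau\rangle^2\|w_\tau\|_{C^1}\,d\tau<\infty.\]
Consequently $|Z_{u\Omega_0}|\lesssim\mm_0$. If $u(z_0)=0$, then $|Z_{u\Omega_0}|\le\mathsf n$ for a function $\mathsf n\lesssim\mm_0$ which is subadditive on triangles, additive on direct sums and invariant under shifts and translations. It satisfies $\mathsf n(E)\lesssim\delta\,\mm_0(E)$ when $E$ is supported within $\delta\ge h$ of $z_0$.
\end{lemma}

\begin{proof}
Expand $u$ in a Fourier series, whose coefficients decay faster than any exponential. In one variable, for real $b\ne0$, we have $e^{bz}dz=b^{-1}d(\chi(x)e^{bx}e^{iby})$ on the strip, where $\chi$ is a cutoff. Fourier inversion of $\chi(x)e^{bx}$ gives the required representation, with norm at most $Ce^{C|b|}$. The form $dz$ is a superposition of the constant forms $d\ell_\tau$. Taking products proves the first claim, and the bound on $Z$ follows from \eqref{eq-charge} and \eqref{eq-flat}.

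If $u(z_0)=0$, we may replace $w_\tau$ by $w_\tau-w_\tau(\ell_\tau(z_0))$. Define $\mathsf n$ by the integral of \eqref{eq-charge} over $\tau$, with dimension in place of $\chi$ and $\|w_\tau\|_{C^1}\min(2,|c-\ell_\tau(z_0)|)$ in place of $w$. If $E$ is supported within $\delta$ of $z_0$, then only $|c-\ell_\tau(z_0)|\lesssim\langle\tau\rangle\delta$ contributes.
\end{proof}

\begin{proposition}\label{prop-variable}
For $m$ large, $\sigma_0$ deforms to a stability condition $\sigma$ with central charge $Z_\Omega$. Its phases and the logarithms of its masses differ from those of $\sigma_0$ by an amount bounded independently of $m$.

Suppose $E$ lies in a fixed range of degrees, is killed by $T^d$, and is supported within a small distance $\delta\ge h\sqrt d$ of a point $z_0$ with $|x|_\infty\le R_0-1$. Then
\begin{equation}\label{eq-local}
\mm^q(E)=\big|e^{(1-iq)f(z_0)}\big|\,\mm^q_0(E)+O(\sqrt\delta)\,\mm_0(E).
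\end{equation}
\end{proposition}

\begin{proof}
We deform along $e^{sf}\Omega_0$, $s\in[0,1]$, and write $\mm_s$ for the mass. Let $c_0>0$ be the infimum of $|e^{sf}|$ over all $s$ and all points of the strip. Suppose the deformation exists on $[0,s_1]$ and satisfies $\mm_s\ge\frac14c_0\mm_0$ there. By Lemma \ref{lem-radon}, $|\partial_sZ|\lesssim|Z|$ on semistable objects. So the deformation continues for a definite time, and the $\mm_s$ are uniformly comparable with $\mm_0$ and $\Cr$. It suffices to prove \eqref{eq-local} on $[0,s_1]$, and to improve $\frac14$ to $\frac12$.

\emph{Proof of \eqref{eq-local}.} When $d=1$ we allow any $z_0$ in the strip, and when $q=0$ we allow any degrees. Fix $s$, and let $M$ run over the stable factors of $E$, which are killed by $T$. Apply Lemma \ref{lem-cut} with $Rh\approx\sqrt\delta$. We may choose the offsets so that $\Phi_1E=E\otimes K$, the box of $\Phi_1$ lies within $O(\sqrt\delta)$ of $z_0$, and $\sum_M\mm_s(\Phi_*M)\lesssim\sqrt\delta\,\mm_0(E)$. By subadditivity,
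\begin{align*}
4^N\mm_s(E)&\le\sum_M\mm_s(\Phi_1M),\\
\sum_M\sum_i\mm_s(\Phi_iM)&\le4^N\mm_s(E)+O(\sqrt\delta)\,\mm_0(E).
\end{align*}
So the objects $\Phi_iM$ with $i\ne1$ have total mass $O(\sqrt\delta)\,\mm_0(E)$. Let $\mathsf n$ be given by Lemma \ref{lem-radon} for $u=(f-f(z_0))e^{sf}$. Then
\[4^N\sum_M\mathsf n(M)\le\sum_M\mathsf n(\Phi_1M)+O(\sqrt\delta)\,\mm_0(E)\lesssim\sqrt\delta\,\mm_0(E).\]
As $|\partial_sZ(M)-f(z_0)Z(M)|\le\mathsf n(M)$, Lemma \ref{lem-variation} gives
\[\partial_s\mm^q_s(E)=\re\big((1-iq)f(z_0)\big)\,\mm^q_s(E)+O(\sqrt\delta)\,\mm_0(E),\]
which integrates to \eqref{eq-local}.

\emph{Improving the constant.} Let $E$ be killed by $T$, and apply Lemma \ref{lem-cut} with $d=1$. Using \eqref{eq-local} on each piece, for suitable offsets we have
\begin{align*}
4^N\mm_s(E)&\ge\big(c_0-C\sqrt{Rh}\big)\sum_i\mm_0(\Phi_iE)-CR^{-1}\mm_0(E)\\
&\ge4^N\big(c_0-C\sqrt{Rh}-CR^{-1}\big)\mm_0(E).
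\end{align*}
Choosing first $R$ and then $m$ large gives $\mm_s(E)\ge\frac12c_0\mm_0(E)$. This applies to stable objects, and hence by subadditivity of $\mm_0$ to all objects.
\end{proof}

Since $\sigma$ is at bounded distance from the hearts $\cA_\tau$, the measure $\mm_E$ is defined by truncation for every bounded above complex with $\Cr^q(E)<\infty$. Subadditivity and the estimate $\mm^q\lesssim\Cr^q$ pass to the limit.

\subsection{Limits of Lattice Sheaves}

All limits below are taken along fixed non-principal ultrafilters. Let $v$ be a uniformly distributed element of a fundamental domain, of size $O(h)$, for the Heisenberg lattice with steps $(h,h,h^2)$. Let $u_{\tau,c}$ be a function for which the graph of $du_{\tau,c}$ is the plane $\{\ell_\tau=c\}$. We ignore the countably many $\tau_a$ which are walls for some $m$.

\begin{lemma}\label{lem-discrete}
Let $F=F_m$ be compactly supported tame sheaves, with shadows in a fixed compact subset of $\{|x|_\infty<R_0-1\}$ and with $|F|^q$ bounded. Then, locally uniformly in $\tau$,
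\begin{gather*}
\EE\int\sum_je^{q\pi j}n_j(\kk_{g_{\tau,c}},vF)\,dc\lesssim1,\\
\EE\int\sum_je^{q\pi j}\Big|h^2\sum_{g\in g_{\tau,c}+h^2\Z}\dim H^{-j}(\Pi vF)(g)-\lambda_j(\kk_{u_{\tau,c}},F)\Big|\,dc\lesssim h.
\end{gather*}
\end{lemma}

\begin{proof}
The expected number of intersections of the shadow of $vF$ with faces of the lattice, counted with weights, is $\lesssim h^{-N}$. A given face belongs to the graph of $dg_{\tau,c}$ for a set of $c$ of measure $\lesssim h^N$. The first claim now follows from Theorem \ref{thm-morse}, and the same bound holds for $\kk_{u_{\tau,c}}$ by the coarea formula.

For the second claim, the sum over $g$ measures the length of each bar with error at most $h^2$. The functions $g_{\tau,c}$ and $u_{\tau,c}$ differ by a constant plus $O(h)$, and $vF$ is $O(h)$-interleaved with $F$.
\end{proof}

The next lemma is the source of integrality.

\begin{lemma}\label{lem-cycle}
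Let $A=A_m\in\cC$ lie in a fixed range of degrees, with $\Cr(A/T)\lesssim h^2$. Then there is an integral Lagrangian cycle $Y$ over $\{|x|_\infty<R_0-3\}$ with the following property. For every $\tau$, every $w\in C^1$, every compactly supported $H\ge0$ over this cube and every sufficiently large $J$,
\[\lim_{s\to0}\lim_{m\to\infty}\frac1s\int w(c)\sum_{j\le J}(-1)^j\lambda_j(\kk_{u_{\tau,c}},C_{sH}\kappa A)\,dc=Y\big(Hw(\ell_\tau)\,d\ell_\tau\big).\]
\end{lemma}

\begin{proof}
Let $F=\kappa A$. By Lemma \ref{lem-mass}, each $|F|_j$ is bounded over $\{|x|_\infty\le R_0-1\}$. Moreover there is $J_0$ such that, for the test sheaves used below, all bars in degree $-j\le-J_0$ have length $O(h^2)$. In particular the left-hand side does not depend on $J\ge J_0$.

Fix a small $\veps>0$, and take the standard unimodular triangulation of mesh $\veps$ of a cube $D$ of half-width approximately $R_0-2$. Its toric variety $\cX'$ is smooth, with functor $\kappa'$. We move this whole structure by a random element of the Heisenberg group at scale $\veps$.

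Let $\bar F$ be the truncation of $F$ at a fixed degree far below $-J_0$. It is constructible, and over $D$ it has compact support. Its shadow is bounded, as truncation preserves convex cone bounds on microsupport \cite[\S5.2]{KS}. On each simplex $\Delta$, the complexes $\RHom(\kk_\ell|_\Delta,\bar F|_\Delta)$, for $\ell$ integral affine, form a graded module over the ring of the chart. They are finite-dimensional. By the microlocal Morse lemma they vanish when $\ell$ is large at a vertex, and equal the corresponding complexes on the opposite face when $\ell$ is very negative at a vertex. So these modules are finitely generated, and they glue to a perfect complex $E'$ on $\cX'$ with $E'(g)=\RHom(\kk_g|_D,\bar F|_D)$.

By Lemma \ref{lem-microstalk}, the microstalks of $\kappa'E'$ over interior cells are the groups $\Hom^*(S,\bar F)$. Here $S$ runs over lattice translates of finitely many sheaves, each of which is killed by $\veps^2$ and has shadow of size $O(\veps)$. Averaging Theorem \ref{thm-morse} over the random translation, in degrees unaffected by the truncation we have
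\[\EE\sum_S\dim\Hom^{-j}(S,F)\lesssim_j
\begin{cases}\veps^{-N}&\text{for all }j,\\ \veps^{-N-2}h^2&\text{for }j\ge J_0.\end{cases}\]

For $m$ large we can therefore choose the translation so that the sum over $j<J_0$ is $\lesssim\veps^{-N}$, and so that the groups \emph{vanish} for $J_0\le j\le J_0+C$, with $C$ as large as we please. These groups include the fibres of $E'$ at all the fixed points. So the cohomology of $E'$ has a gap longer than $\dim\cX'$, and $E'$ splits as a direct sum. Let $F'$ be the image under $\kappa'$ of the summand above the gap. It is bounded and constructible, and $|F'|^0\lesssim1$ over the interior of $D$, uniformly in $\veps$ and $m$. By Federer--Fleming,
\[Y:=\lim_{\veps\to0}\lim_{m\to\infty}\CC(F')\]
is an integral Lagrangian cycle there.

Fix $\tau$ and $H$, and write $u=u_{\tau,c}$. For $s$ small, $\phi^{-sH}\kk_u=\kk_{u'}$, where $u'\le u$ has bounded second derivatives and equals $u$ outside a compact set. Up to shift, $\Hom^*(\kk_u,C_{sH}F)$ is $\Hom^*(\kk_{\{u'\le\beta<u\}},F)$. Rounding $u'+b$ and $u+b$ up to lattice functions, for $b\in\R$, preserves order and changes them by $O(\veps^2)$. After rounding, $F$ and $F'$ give the same groups in all degrees above the middle of the gap, and $F'$ gives none in lower degrees.

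The two families of bars are therefore $O(\veps^2)$-interleaved in these degrees. Their numbers have bounded integral in $c$. So replacing $F$ by $F'$ changes the integral in the statement by $O(\veps^2)$. By \eqref{eq-index}, the integral for $F'$ is $s\CC(F')(Hw\,d\ell_\tau)+o(s)$, uniformly in $\veps$ and $m$.
\end{proof}

\subsection{The Obstacle Problem}

\begin{proof}[Proof of Theorem \ref{thm-obstacle}]
Let $G$ be a sheaf quantising $\Lambda$. Where $\Lambda$ is a graph over $x$, the sheaf $G$ is microlocally $\kk_g[j]$, and the matrix $B=\partial y/\partial x$ is conjugate by a diagonal matrix to a symmetric one. The function $j\pi+\operatorname{tr}\arg(B-i)$, with arguments in $(-\pi,0)$, extends to a continuous Lagrangian angle for $\Omega_0$ \cite[\S7.5]{KS}. After shifting $G$, we may assume that it equals $\psi-\im f$.

\emph{Step 1: Truncation.} Choose $G_m=vG$ so that the first bound of Lemma \ref{lem-discrete} holds for this $v$, on average over $\tau\in[0,1]^N$. Then $\Pi G_m\in\cC$ and $\Cr(\Pi G_m/T)\lesssim h^2$. Let
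\[A^+\to\Pi G_m\to A^-\]
be the decomposition for $\sigma$ into parts of phase $>0$ and $\le0$. Both lie in a fixed range of degrees. For each $d$, the object $A^+/T^d$ has phases $>0$, and $(A^-/T^d)[-1]$ has phases $\le0$. Hence $\len_\alpha(A^+/T^d)\le\len_\alpha(\Pi G_m/T^d)$ for $\alpha\ge0$. Since $Z(A^+/T^d)=0$,
\begin{equation}\label{eq-two}
\mm(A^+/T^d)=\int(1-\cos\phi)\,d\mm_{A^+/T^d}\le\int_0^\infty\len_\alpha(A^+/T^d)\,d\alpha\le2\,\mm(\Pi G_m/T^d).
\end{equation}
The case $d=1$ shows that Lemma \ref{lem-cycle} applies to $A^+$, and we let $Y$ be the resulting cycle. Set $F^+=\kappa A^+$ and $F^0=G_m$, and let $F^-$ be the cone of $F^+\to F^0$. Then $\Pi F^\pm=A^\pm$, and the three measures $|F^\bullet|^{q_0}$ are bounded.

\emph{Step 2: Localisation.} Let $U$ be a finite union of disjoint cubes, whose boundaries are null for $\|Y\|$ and for the limits of these measures. Choose commuting Hamiltonians $H,H'$ with values in $[0,1]$ and disjoint supports. We take $H$ supported in $U$, and $H+H'=1$ outside a thin neighbourhood of $\partial U$. Define measures on $\R$ by
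\[\mm^\bullet_U:=\lim_{H\to\mathbf 1_U}\ \lim_{s\to0}\ \lim_{m\to\infty}\ s^{-1}\,\EE\,\mm_{\Pi vC_{sH}F^\bullet},\qquad\bullet\in\{+,0,-\}.\]
Here $s$ runs over $4^{-i}R_0^2$, so that $s=dh^2$ with $d\in\Z$ for $m$ large. By Lemma \ref{lem-discrete} and \eqref{eq-crofton},
\begin{equation}\label{eq-dens}
\int e^{q_0\phi}\,d\mm^\bullet_U\lesssim\lim_m|F^\bullet|^{q_0}(\overline U).
\end{equation}
The three measures satisfy the inequalities for $\len_\alpha$ given by the triangle $F^+\to F^0\to F^-$ and its rotations. We claim also that
\begin{equation}\label{eq-retract}
\len_\alpha(\mm^\pm_U)\le\lim_{s\to0}\lim_{m\to\infty}s^{-1}\len_\alpha(A^\pm/T^d).
\end{equation}

To see this, write $F=F^\pm$, and let $Q$ be the cone of $C_{sH'}F\to F/s$. The composite $C_{sH}F\to F/s\to Q$ has cone $C_{s(1-H-H')}\phi^{s(H+H')}F$, whose contribution vanishes in the limit by \eqref{eq-crofton}. Both $C_{sH}F$ and $Q$ have bounded shadow, so we also have maps
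\[vC_{sH}F\langle-Ch\rangle\to F/s\to vQ\langle Ch\rangle.\]
The cone of their composite differs from the previous one by a term with bounded measure $|\cdot|^{q_0}$ which is killed by $O(h)$. This term is negligible by Lemma \ref{lem-discrete}. Now apply $\Pi$ and take cohomology in the heart of phases $(\alpha,\alpha+\pi]$. The composite has negligible kernel and factors through the cohomology of $A^\pm/T^d$, which proves \eqref{eq-retract}. In particular,
\begin{equation}\label{eq-supp}
\operatorname{supp}\mm^+_U\subset[0,C],\qquad\operatorname{supp}\mm_U^-\subset[-C,\pi].
\end{equation}

Next, we claim that
\begin{equation}\label{eq-moment}
\int e^{i\phi}\,d\mm^+_U=Y(\mathbf 1_U\Omega),\qquad\int e^{i\phi}\,d\mm^0_U=\int_{\Lambda\cap U}\Omega.
\end{equation}
Indeed, truncate $\Pi vC_{sH}F^+$ with respect to $\sigma$ at a large phase. By \eqref{eq-supp}, the mass at nearby phases is negligible. So by Proposition \ref{prop-flat}, the Euler characteristics in \eqref{eq-charge} for the truncated object agree, up to a negligible error, with the sums over $j\le J$ for the original one. The first identity follows from Lemmas \ref{lem-radon}, \ref{lem-discrete} and \ref{lem-cycle}, the integral over $\tau$ being dominated by \eqref{eq-flat}. The second follows in the same way from \eqref{eq-index}.

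\emph{Step 3: The obstacle is locally semistable.} Let $U$ be a cube shrinking to a point $p$ at which $\Lambda$ is an embedded graph. We divide all measures by $\int_{\Lambda\cap U}|\Omega|$. By Lemma \ref{lem-discrete} and the last part of Theorem \ref{thm-morse}, the corresponding limit of $s^{-1}\EE\Cr^q_\tau(\Pi vC_{sH}F^0)$ is at most
\[e^{qj\pi}\,\frac{\big|\det(B-\tau)^{1-iq}\big|}{\big|e^{f(p)}\det(B-i)\big|}.\]
Here $\tau$ is regarded as a diagonal matrix, and the argument of the determinant is $-\pi\operatorname{ind}(B-\tau)$. This is the boundary value of its argument on $\HH^N$.

The determinant is affine in each $\tau_a$ and has no zero in $\HH^N$, so its logarithm is the Poisson integral of its boundary values. By the second inequality in \eqref{eq-flat}, Fatou's lemma and \eqref{eq-local}, the normalised limit $\mm^0$ of $\mm^0_U$ therefore satisfies
\[\int e^{q\phi}\,d\mm^0\le e^{q\psi(p)}\qquad\text{for every }q\in\R.\]
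By \eqref{eq-moment} it has mass at least $1$, so $\mm^0=\delta_{\psi(p)}$.

\emph{Step 4: The mass bound.} Cut $F^0/s$ along a fine cubical grid, as in Step 2. By Step 3, \eqref{eq-dens} and subadditivity,
\[\lim_{s\to0}\lim_{m\to\infty}s^{-1}\,\EE\,\mm(\Pi v(F^0/s))\le\int_\Lambda|\Omega|.\]
We may omit $v$, since $vF^0$ and $F^0$ are $O(h)$-interleaved and both satisfy the bound on the number of bars. Combining this with \eqref{eq-two}, \eqref{eq-retract} and \eqref{eq-moment} gives $\sum_i|Y(\mathbf 1_{U_i}\Omega)|\le2\int_\Lambda|\Omega|$ for disjoint cubes $U_i$. As $Y$ is Lagrangian, this is the required bound.

\emph{Step 5: The phase.} If $\overline U$ misses $\Lambda$, then $\mm^0_U=0$, so $\mm_U^-$ is the translate of $\mm^+_U$ by $\pi$. By \eqref{eq-supp} the measure $\mm^+_U$ is concentrated at $0$. Thus $Y\res\Omega\ge0$ away from $\Lambda$.

As $Y$ is rectifiable, it remains to identify the density $\zeta$ of $Y\res\Omega$ with respect to $|\Omega|$ at almost every $p\in\Lambda$. By \eqref{eq-dens}, at almost every $p$ the normalised measures have finite limits $\mm^\pm$. We have $\int e^{i\phi}d\mm^+=\zeta$ and $\int e^{i\phi}d\mm^-=e^{i\psi}-\zeta$. The triangle inequalities, Step 3 and \eqref{eq-supp} give
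\[\operatorname{supp}\mm^+\subset[0,\max(0,\psi)],\qquad\operatorname{supp}\mm^-\subset[\min(\pi,\psi),\pi].\]
If $\psi\le0$, then $\zeta\ge0$. If $\psi\ge\pi$, then $\zeta-e^{i\psi}\ge0$. If $0<\psi<\pi$, the first inclusion gives $\zeta=ke^{i\psi}+r$ with $k,r\ge0$, and the second gives $k\le1$. This is \eqref{eq-obstacle}.
\end{proof}

\section{Lagrangian Mean Curvature Flow in $X$}\label{sec-flow}

We now return to $X$ and $L$ as in Theorem \ref{thm-flow}. Let $w=x+iy$ be a coordinate on $\C$, and give $X\times\C$ the product metric and the volume form
\[\Omega_\veps:=e^{-w/\veps}\,\Omega\wedge dw.\]
Fix $C_0>\sup|\theta|+\pi$, and write $\vartheta=y/\veps$. Let $\gamma\subset\C$ be the curve which comes in from $x=+\infty$ along $\vartheta=-C_0$, goes up the line $x=0$, and leaves along $\vartheta=C_0$. On the three pieces of $L\times\gamma$ we take the angle $\psi$ to be
\begin{equation}\label{eq-angles}
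\theta+C_0+\pi,\qquad\theta-\vartheta+\tfrac\pi2,\qquad\theta-C_0.
\end{equation}

\subsection{Reduction to $\C^N$}

\begin{proposition}\label{prop-reduction}
There is a locally integral Lagrangian cycle $Y$ in $X\times\C$, with $\int e^{-x/\veps}d\|Y\|<\infty$, which solves the obstacle problem \eqref{eq-obstacle} for $L\times\gamma$ and $\Omega_\veps$.
\end{proposition}

We will realise $X$ as the critical locus of a holomorphic function, and replace $L$ by its Lefschetz thimble. This is the geometric form of Kn\"orrer periodicity. We first deal with the metric.

\begin{lemma}\label{lem-kahler}
On any compact subset of $X$, the potential $\varphi$ is a smooth limit of sums $\sum_a\varphi_a(z_a)$, where $z:X\to\C^{N-1}$ is a proper holomorphic embedding and each $\varphi_a$ is smooth and strictly subharmonic on $\C$.
\end{lemma}

\begin{proof}
By the expansion of the Bergman kernel on complete manifolds \cite[Theorem 6.1.1]{MM}, $\varphi$ is a locally smooth limit of positive multiples of $\log|s|^2$, for holomorphic maps $s:X\to\C^r$. Up to a constant, $\log|s|^2$ is the Gaussian average of $\log|a\cdot s|^2$ over $a\in\C^r$. Where $s\ne0$, it is the smooth limit as $\delta\to0$ of the averages of $\log(|a\cdot s|^2+\delta)$, since these are functions of $|s|$ with the evident scaling. Approximate the average by a Riemann sum, and add a small multiple of the squared norm of a proper embedding.
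\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-reduction}]
Exhaust $X$ by relatively compact open sets $X_j$, and choose approximations as in Lemma \ref{lem-kahler} whose K\"ahler forms $\omega_j$ converge to $\omega$. By Moser's argument there are exact Lagrangians $L_j$ for $\omega_j$ which converge smoothly to $L$.

Let $\eta_0(x)$ be positive exactly on $(0,3j)$, with simple zeros, and let $\gamma_j$ be the closed curve $y=\pm\eta_0'\sqrt{\eta_0}$. We choose $\eta_0$ so that $\eta_0'\sqrt{\eta_0}$ increases from $0$ to $C_0\veps$ on $[0,\frac1j]$ and is constant on $[\frac1j,j]$, and so that $\gamma_j$ has length $O(j)$. Then $L_j\times\gamma_j$, with its angle, converges to $L\times\gamma$, and has bounded weighted volume. By Federer--Fleming it suffices to solve the obstacle problem for $L_j\times\gamma_j$ in $X_j\times\C$, with the mass bound of Theorem \ref{thm-obstacle}. Fix $j$.

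\emph{The potential.} We may assume that the codimension $e$ of $X\subset\C^{N-1}$ is at least $n$. The normal bundle is then trivial by \eqref{eq-X}, and holomorphically so by Grauert's theorem. By Cartan's Theorem B there are entire functions $g_1,\dots,g_e$ which vanish on $X$ and have independent differentials there. Multiplying $g_1$ by an entire function, we arrange that the standard volume form $dz$ of $\C^N=\C^{N-1}\times\C$ equals $\Omega\wedge dw\wedge dg$ along $X\times\C$. Define
\[W:=\sum g_i^2,\qquad\Omega^\lambda:=(\lambda/\pi)^{e/2}\,e^{-\lambda W-w/\veps}\,dz.\]
The K\"ahler form on $\C^N$ is a product. We modify its first $N-1$ factors outside a large disc, so that $\rho_a(z_a)\ge\sup_{|z|_\infty\le|z_a|}|dW|$ near infinity. The largest coordinate then moves with bounded speed under the Hamiltonian flow of $\re W$, so this flow is complete.

\emph{The obstacle.} For $\delta$ small, let $\Theta$ be the set of points near $X$ with $\re W\le2\delta$ whose downward gradient trajectory for $\re W$ converges to a point of $L_j$. This is the thimble of $L_j$. It is a smooth Lagrangian disc bundle over $L_j$, on which $\im W=0$ (see \cite{Perutz}). Along $L_j$ its fibres are real forms of the quadratic form $W$, so $dg$ is real on them. Hence $\Theta$ is exact and zero-Maslov.

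Let $\eta_1$ vanish on $(-\infty,\delta]$, with $\eta_1'>0$ afterwards and $\eta_1(2\delta)>\max\eta_0$. Let $\eta=\eta_0(x)-\eta_1(\re W)$, with Hamiltonian flow $\phi_\eta^r$, and define
\[\Lambda:=\big\{\phi^r_\eta(p)\,:\,p\in\Theta\times\R,\ r^2=\eta(p)\big\}.\]
As $0$ is a regular value of $\eta$ on $\Theta\times\R$, this is a closed, connected, exact immersed Lagrangian. Its two halves are the images of $(\Theta\times\R)\cap\{\eta>0\}$ under the flows of $\pm\frac23\eta^{3/2}$.

The functions $\im W$ and $y$ vanish on $\Theta\times\R$. Along a non-constant orbit of $\eta$, one of them is strictly monotone. So double points of $\Lambda$ are fixed points of the flow, and at these the two actions differ by $\frac43\eta^{3/2}>0$. The Legendrian lift of $\Lambda$ is therefore embedded. The same holds with $s\eta$ in place of $\eta$ for $0<s\le1$, and for small $s$ we obtain the double in Theorem \ref{thm-double}. Hence $\Lambda$ is quantisable.

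We have $\re W\ge0$ on $\Lambda$, and $\Lambda$ coincides with $\Theta\times\gamma_j$ where $\re W\le\delta$. By Laplace's method, $\Omega^\lambda|_\Lambda$ and its absolute value converge as $\lambda\to\infty$ to $\Omega_\veps|_{L_j\times\gamma_j}$ and its absolute value. The angle on $\Theta\times\gamma_j$ is independent of $\lambda$. Let $Y^\lambda$ be given by Theorem \ref{thm-obstacle} for $\Lambda$ and $\Omega^\lambda$.

\emph{The limit $\lambda\to\infty$.} We work in a thin tubular neighbourhood of $X_j\times\C$, in which $|dW|\gtrsim|g|$ and $g$ vanishes only on $X$. Let $\chi\ge0$ be a cutoff function. Applying Stokes' theorem to $\chi\sum_a\overline{\partial_aW}\,\iota_{\partial_a}\Omega^\lambda$ gives
\[Y^\lambda\big(\chi|dW|^2\,\Omega^\lambda\big)=O(\lambda^{-1}).\]
The contribution of $\Lambda$ in \eqref{eq-obstacle} tends to zero, and the rest is non-negative. So the bounded measures $|\Omega^\lambda|\,\|Y^\lambda\|$ concentrate on $X\times\C$.

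Put $\zeta=\sqrt\lambda\,g$. In one variable, for $c\in[0,1]$, the error function gives
\[\pi^{-1/2}e^{-\zeta^2}d\zeta=d\mathbf 1_{\{\re\zeta>c\}}+du_c,\qquad|u_c|\lesssim|e^{-\zeta^2}|.\]
Apply this to each $\zeta_i$ in turn, noting that $|e^{-\zeta_i^2}|\gtrsim1$ where $0\le\re\zeta_i\le1$. We find that the slice $\langle Y^\lambda,\re\zeta,c\rangle$, suitably oriented, differs from $Y^\lambda\res(\lambda/\pi)^{e/2}e^{-\lambda W}dg$ by the boundary of a current whose local mass is $O(\lambda^{-1/2})$ on average over $c\in[0,1]^e$. On average, the mass measure of the slice is locally $\lesssim|\Omega^\lambda|\,\|Y^\lambda\|$.

For suitable $c=c_\lambda$, the slices therefore subconverge to an integral cycle $Y_j$ in $X_j\times\C$. It is Lagrangian because the slices are isotropic. Since $dz=\Omega\wedge dw\wedge dg$ along $X\times\C$, we have $Y_j\res\Omega_\veps=\lim Y^\lambda\res\Omega^\lambda$. Both \eqref{eq-obstacle} and the mass bound pass to this limit.
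\end{proof}

\subsection{Lagrangian Translators}

Let $Y$ and $k$ be as in Proposition \ref{prop-reduction}, and set
\[S=S^\veps:=Y-k\,(L\times\gamma).\]
By \eqref{eq-angles}, $k=1$ on the lower ray and $k=0$ on the upper ray. On the vertical piece $\sin\psi\ne0$ almost everywhere, so the imaginary part of \eqref{eq-obstacle} shows that $k$ is the multiplicity of $Y$. Thus $S$ is integer rectifiable, with boundary in the vertical piece, and $S\res\Omega_\veps\ge0$.

In other words, $S$ is calibrated by $\re\Omega_\veps$ for the weight $e^{-x/\veps}$. Away from its boundary it satisfies
\begin{equation}\label{eq-stationary}
\int\big(\operatorname{div}_SV-\veps^{-1}\langle V,\partial_x\rangle\big)e^{-x/\veps}\,d\|S\|=0,
\end{equation}
so it is a translator with $\vec H=-\veps^{-1}\partial_x^\perp$. As $S$ is Lagrangian, $|\nabla x|^2+|\nabla y|^2=1$ and $|\vec H|=|\nabla\vartheta|$. Since $X$ is complete and the weighted mass is finite, \eqref{eq-stationary} holds for bounded vector fields with bounded derivative.

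\begin{lemma}\label{lem-translator}
The current $S$ is supported in $\{x\ge0,\ |\vartheta|\le C_0\}$, and for $0\le t_1<t_2$,
\begin{equation}\label{eq-ilmanen}
\veps\int_{x>0}|\vec H|^2\,d\|S\|\le\vol(L),\qquad\veps\,\|S\|(\{t_1<\veps x<t_2\})\le(t_2-t_1+\veps^2)\vol(L).
\end{equation}
For $\eta\in C^1_c(0,\infty)$ and any smooth function $G$ of $\vartheta$,
\begin{equation}\label{eq-entropy}
\int\eta'(x)\big(G|\nabla x|^2-G'\langle\nabla x,\nabla y\rangle\big)\,d\|S\|=\veps\int\eta(x)(G+G'')|\nabla\vartheta|^2\,d\|S\|.
\end{equation}
\end{lemma}

\begin{proof}
Take $V=\zeta(x)\partial_x$ in \eqref{eq-stationary}, with $\zeta\ge0$ non-increasing and supported in $\{x<0\}$. This shows that $x\ge0$ on $S$. Taking $V=\zeta(y)\partial_y$ shows that $\nabla y=0$ where $|\vartheta|>C_0$. So for almost every $c>C_0$ the current $S\res\{|\vartheta|>c\}$ is a cycle. It vanishes by Stokes' theorem, because $\Omega_\veps$ has the primitive $\pm\veps e^{-w/\veps}\Omega$, which is bounded by the weight.

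For the same reason $Y(\Omega_\veps)=0$. By \eqref{eq-angles},
\[\frac1\veps\int e^{-x/\veps}\,d\|S\|=-\frac1\veps\int_{L\times\gamma}k\re\Omega_\veps=\int_L\Big(\cos(\theta+C_0)+\int_{-C_0}^{C_0}k\sin(\theta-\vartheta)\,d\vartheta\Big).\]
Here $k=1$ for $\vartheta<\theta-\frac\pi2$, and this range cancels the first term. Also $k=0$ for $\vartheta>\theta+\frac\pi2$, and the remaining range contributes at most $1$. So the right-hand side is at most $\vol(L)$.

To prove \eqref{eq-entropy}, use $V=e^{x/\veps}\eta\,(G\partial_x-G'\partial_y)$. The case $G=1$ shows that $M(a):=\int_{\{x=a\}}|\nabla x|$ is non-increasing, with total decrease $\veps\int|\vec H|^2$. Taking $V=\zeta(x)\partial_x$ with $\zeta$ approximating $\mathbf 1_{(0,\infty)}$ gives $M(0+)\le\veps^{-1}\int e^{-x/\veps}d\|S\|\le\vol(L)$. Both estimates in \eqref{eq-ilmanen} follow, since $1=|\nabla x|^2+\veps^2|\vec H|^2$.
\end{proof}

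\subsection{Long-Time Existence}

\begin{proof}[Proof of Theorem \ref{thm-flow}]
The translates $S^\veps-\veps^{-1}t\,\partial_x$ form integral Brakke flows away from their boundaries, and lie in $\{|y|\le C_0\veps\}$. The image of $S^\veps$ under $(p,w)\mapsto(p,\veps x)$ has boundary $L\times\{0\}$, up to a fixed sign. The part of $S^\veps$ in $\{x=0\}$ has zero image, being isotropic of dimension $n+1$ in $X$.

The bounds \eqref{eq-ilmanen} are those on which the passage to the limit in \cite[\S8]{Ilmanen} is based, and that argument now applies. Along a sequence $\veps\to0$, the flows converge to the product of the $x$-axis with an integral Brakke flow $\mu_t$ in $X$, of mass at most $\vol(L)$. The images converge to a locally integral current whose slices $Y_t$ are weakly continuous in $t$, and (i) holds.

For (ii), regard $\veps\|S^\veps\|$ as a measure in the variables $t=\veps x$, $p$, $\vartheta$ and the oriented tangent plane. By \eqref{eq-ilmanen}, a subsequence converges to a measure $V_t\,dt$. Since $\veps\int|\partial_x^\perp|^2\to0$, the limiting planes have the form $P\times\R$, where $P$ is Lagrangian and $\Omega(P)=e^{i\vartheta}$. For almost every $t$, the weight of $V_t$ is $\mu_t$ and its current is $Y_t$. Its first variation is locally bounded, again by \eqref{eq-ilmanen}. By Allard's rectifiability theorem, $P$ is almost everywhere the tangent plane of $\mu_t$. This proves (ii).

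For (iii), let $L_t$ be the smooth flow on a compact time interval. Let $u$ be a smooth function which equals $\operatorname{dist}^2(\cdot,L_t)$ near $L_t$, is positive elsewhere, and is constant outside a tube. Then $\partial_tu-\operatorname{tr}_P\nabla^2u\le Cu$ for every $n$-plane $P$. By Brakke's inequality and Gronwall's lemma, $\int u\,d\mu_t=0$. The constancy theorem on the spacetime track now gives $Y_t=L_t$. As $\mu_t$ has mean curvature in $L^2$ for almost every $t$, its multiplicity on $L_t$ is a constant. This constant is non-increasing in $t$ by Brakke's inequality. It is initially $1$, and is always at least $1$.

For (iv), the limit of \eqref{eq-entropy} shows that $\int G(\vartheta)\,dV_t$ is non-increasing for every convex $G\ge0$. The boundary of $S^\veps$ lies in $\{|\vartheta-\theta|\le\frac\pi2\}$. So the first argument in Lemma \ref{lem-translator} gives $\vartheta\in[a-\frac\pi2,b+\frac\pi2]$ on $S^\veps$. For small $t$, part (iii) shows that $\vartheta$ agrees modulo $2\pi$ with the angle of $L_t$, which lies in $[a,b]$. As $b-a<\pi$, the two are equal.

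Taking $G$ to vanish exactly on $[a,b]$, we conclude that $\vartheta\in[a,b]$ on the support of $V_t$ for almost every $t$. A plane has at most one orientation with angle in $[a,b]$. So there is no cancellation, and $\mu_t=\|Y_t\|$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm-conv}]
Let $\varrho$ be the function given by convexity at infinity. Let $\zeta$ be convex, non-decreasing and eventually linear, and let it vanish exactly on $(-\infty,c]$ for a large $c$. Apply Brakke's inequality to $\zeta(\varrho)$, cut off between $\varrho=R$ and $\varrho=2R$. The error is at most $C\mu_t(\{\varrho\ge R\})$, which tends to zero as $R\to\infty$. So all the $\mu_t$ are supported in the compact set $K=\{\varrho\le c\}$.

Let $\hat Y^\veps_t$ be the image of the slice of $S^\veps$ at $\veps x=t$ under $(p,w)\mapsto(p,\vartheta)$. For almost every $t$ this is a locally integral cycle in $X\times[-C_0,C_0]$, on which $\omega$ vanishes. Passing to a subsequence, the integrals of $\veps|\nabla\vartheta|^2$ over $\{j<\veps x<j+1\}$ converge to numbers $d_j$, and $\sum d_j\le\vol(L)$.

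By the coarea formula, \eqref{eq-ilmanen} and the Cauchy--Schwarz inequality,
\begin{gather*}
\limsup_{\veps\to0}\int_j^{j+1}\mathbf M(\hat Y_t^\veps\res d\vartheta)\,dt\le C\sqrt{d_j},\\
\limsup_{\veps\to0}\int_j^{j+1}\mathbf M(\hat Y^\veps_t)\,dt\le\vol(L)+C\sqrt{d_j}.
\end{gather*}
Since $\veps\int|\partial_x^\perp|^2\to0$, the measures $\hat Y_t^\veps\res e^{-i\vartheta}\Omega$ differ from non-negative ones by errors whose mass tends to zero in $L^1_{loc}(dt)$.

By Fatou's lemma we may choose $t_j\in[j,j+1]$ and subsequential limits $\hat Y_j$ of $\hat Y^\veps_{t_j}$ which project to $Y_{t_j}$ and satisfy
\[\mathbf M(\hat Y_j)\le\vol(L)+o(1),\qquad\mathbf M(\hat Y_j\res d\vartheta)\to0,\qquad\hat Y_j\res\omega=0,\qquad\hat Y_j\res e^{-i\vartheta}\Omega\ge0.\]
Since $V_t$ is supported over $K$, we may also arrange that the last measure is supported over $K$.

A subsequence converges to an integral cycle $\hat Y$ with the same properties and with $\hat Y\res d\vartheta=0$. It is supported in $K\times[-C_0,C_0]$, and its restriction to $\{\vartheta<c\}$ is a cycle for almost every $c$. Non-zero integral cycles in a compact set have mass bounded below. So $\hat Y$ is supported on finitely many levels $\vartheta_1,\dots,\vartheta_r$.

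The part $\Sigma_i$ at level $\vartheta_i$ is Lagrangian and satisfies $\Sigma_i\res e^{-i\vartheta_i}\Omega\ge0$, so it is special Lagrangian. Finally, $Y_{t_j}$ converges to $\sum\Sigma_i$ within a compact set, and each $Y_{t_j}$ is homologous to $L$.
\end{proof}

\end{document}
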